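# Self-organized criticality of the forest-fire process on lattices and trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Drossel–Schwabl forest fire as the lightning rate λ tends to 0. On ℤ^d, for every d ≥ 2, we prove that the stationary cluster-size distribution lies between two power laws, uniformly in λ, at every scale up to the mean fire size. On the Bethe lattice we prove that the process becomes critical at the percolation time and stays critical, with tail exponent exactly 1/2 and cutoff λ^{-2}. On every nonamenable unimodular transitive graph we construct the parameter-free forest fire, in which clusters burn exactly when they become infinite.

## 1. Introduction

Each site of a graph is vacant or occupied by a tree. At each site, *seeds* fall at rate 1 and *matches* fall at rate λ ∈ (0,1], according to independent Poisson clocks. A seed on a vacant site plants a tree. A match on an occupied site instantly burns its whole occupied cluster. We write η_t for the set of occupied sites and 𝒞_t for the cluster of a fixed site o, which is empty if o is vacant. Define t_c by 1 − e^{−t_c} = p_c, the site percolation threshold.

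Drossel and Schwabl [DS] proposed this model as an example of self-organized criticality. As λ → 0 it should drive itself to a state in which cluster sizes follow a power law, up to a diverging cutoff.

### Previous results

To my knowledge, this prediction has been proved only on the line and on the complete graph.

- **On ℤ.** Van den Berg and Járai [BJ] found the order of the density of vacant sites. Brouwer and Pennanen [BP] proved a stationary power law for sizes up to about λ^{-1/3}. Bressaud and Fournier [BF] found the scaling limit, and deduced a weak power law for sizes up to λ^{-1+o(1)}. Here p_c = 1, so there is no percolation transition.
- **On the complete graph.** For a bond version, Ráth and Tóth [RT] proved that the tail has exponent 1/2 at all times after the critical time. This is the mean-field value predicted in [CFO]. Their proof uses a closed system of equations, which is not available on graphs of bounded degree.
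- **On ℤ^d, d ≥ 2.** The process exists and is unique [Du], and it has a stationary law [St]. The results for λ → 0 concern the plane, near t_c, starting from the empty state [BB2, KMS]. See also [BN] for a threshold variant.
- **On trees and nonamenable graphs.** There are results for the directed binary tree [BB2], for a single large fire [AST, Gr], and for frozen percolation, which has no regrowth [Al].

The formal limit λ = 0+, in which only infinite clusters burn, does not exist on ℤ² [BB1, KMS]. I know of no earlier construction of it on a transitive graph with p_c < 1. The question is discussed in [RST].

### New results

Consider a stationary, translation-invariant forest fire on ℤ^d, or the stationary forest fire on a torus (ℤ/Lℤ)^d with L ≥ 8/λ. Let ε be the density of vacant sites. Let n_k = P(|𝒞| = k)/k be the number of clusters of size k per site. Let s_* = E|𝒞|, the mean number of trees burnt by a match.

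**Theorem 1 (ℤ^d).** Let d ≥ 2. There are c, C > 0 depending only on d such that s_* = ε/λ ≥ cλ^{-d/(d+1)} and, for every integer 1 ≤ s ≤ s_*/2,

$$c\,s^{-3d-1}\ \le\ \frac1\varepsilon\sum_{k=s}^{2ds} n_k\ \le\ \frac1\varepsilon\sum_{k\ge s}n_k\ \le\ C\,s^{-1+1/d}.$$

The case s = 1 shows that the total number of clusters per site is of order ε. So the theorem bounds the proportion of clusters whose size is of order s. In Bernoulli percolation, a polynomial lower bound of this kind fails at every p ≠ p_c.

**Theorem 2 (Bethe lattice).** Start the process empty on the Δ-regular tree 𝕋, with Δ ≥ 3.

(a) For every T there is C such that, for all λ, all t ≤ T and all s ≥ 1,

$$P(|\mathcal C_t|\ge s)\le Cs^{-1/2}.$$

(b) For every bounded interval I ⊂ [t_c, ∞) of positive length there is c > 0 such that

$$\int_I P(|\mathcal C_t|\ge s)\,dt\ge cs^{-1/2}\qquad\text{for all }1\le s\le c\lambda^{-2}.$$

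Moreover ∫_I E|𝒞_t| dt is of order 1/λ as λ → 0. In particular the range of s is optimal up to a constant.

A *parameter-free forest fire* is a process driven by seeds of rate 1, with future seeds independent of the past, that almost surely obeys the following rule at all times t > 0. Let η*_t be η_{t−} together with the site, if any, that receives a seed at time t. Then η_t is the union of the finite clusters of η*_t.

**Theorem 3 (the limit process).** Let G be a connected, locally finite, nonamenable, unimodular transitive graph, for example a nonamenable Cayley graph. Start the process empty.

(a) There are c, C > 0 such that, for all λ, all T ≥ 1 and all s ≥ 1,

$$\frac1T\int_0^T P(|\mathcal C_t|\ge s)\,dt\le Ce^{-c\sqrt{\log s}}.$$

(b) Every sequence λ → 0 has a subsequence along which the process converges in law to a parameter-free forest fire. For every t > t_c, liminf_{λ→0} P(o burns before t) > 0.

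(c) There is a stationary, automorphism-invariant parameter-free forest fire on G. Its clusters are finite and E|𝒞| = ∞.

The last assertion of (b) answers the nonamenable analogue of Open Problem 1.1 of [BB2]. On 𝕋, the limits in (b) inherit both bounds of Theorem 2 for all s.

**What is not proved.** The exponents in Theorem 1 are not expected to be sharp, and I do not show that ε stays bounded away from 0 on ℤ^d. The constants in Theorem 2 depend on the time horizon. Uniqueness of the limit in Theorem 3 is left open.

**Borrowed ideas.** Letting a burnt region regrow is the basic idea in dimension one [BP]. Lemma 4 is an analogue of a mean-field observation in [CRY]. I also use the ghost field [AB], the counting of trifurcations [BK], and a fluctuation bound in the spirit of [AKN]. Section 5.1 adapts Hutchcroft's way of turning a two-arm bound into a tail bound [Hu].

## 2. Preliminaries

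By a forest fire we mean a process with càdlàg coordinates and the following properties. Future clocks are independent of the past. A site becomes occupied exactly when a seed falls on it while it is vacant. It becomes vacant exactly when a match falls on its cluster.

We use one result from the literature.

**Dürre's theorem [Du].** On a graph of bounded degree, for every λ > 0, there is a unique forest fire started empty. It is the almost sure limit of the processes on finite subgraphs exhausting the graph and driven by the same clocks. That is, the trajectory of each site on each bounded time interval eventually agrees with the limit.

By uniqueness, this process is invariant under automorphisms. We can therefore use the mass transport principle [LP, Chapter 8]: under an invariant rule, the expected mass sent by o equals the expected mass received by o.

The expected number of times that o burns during an interval I is

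$$b(I)=\lambda\int_I E|\mathcal C_t|\,dt. \tag{1}$$

Two burnings of o are separated by a seed. Hence b(I) ≤ 1 + |I|, and b([0,T]) ≤ T for the empty start. It follows that a match never hits an infinite cluster. An infinite cluster would persist until it was hit, so all clusters are finite at all times. Fires of size at most s contribute at most λs|I| to (1).

The *age* a_t(x) is the time since x or one of its neighbours last burnt, or t if this has not happened. Let ℋ_t record the times, ignition sites and burnt sets of all fires up to time t.

**Lemma 4.** Start the process empty on a finite graph. Given ℋ_t, the sites are independent at time t. The occupation probability p_x satisfies p_x/(1−p_x) = r(a_t(x)), where r′ = 1 + (1−λ)r and r(0) = 0. In particular r is increasing and

$$a\le r(a)\le e^a-1 .$$

Just before a fire, given the earlier history and the time and site of ignition, the law is this product measure conditioned on the ignition site being occupied.

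*Proof.* Fires occur at total rate λ|η|, which is a sum over sites. So between fires the unnormalized conditional law evolves independently at each site. The weights of "vacant" and "occupied" satisfy w_0′ = −w_0 and w_1′ = w_0 − λw_1. The ratio w_1/w_0 solves the stated equation.

Observing an ignition at x multiplies the law by λ1{x occupied}. Observing that the burnt set is F multiplies it by the indicator that F is occupied and its outer boundary ∂F is vacant. Then F is made vacant. These operations preserve the product form and reset the ratio to 0 on F ∪ ∂F. ∎

By Dürre's theorem, the sites are also independent given the ages in infinite volume.

**Convention.** Whenever we condition on ℋ_t, we work on a large finite ball. We derive inequalities whose constants do not depend on the ball, and then pass to the limit. Mass transport is applied only after this limit.

## 3. The stationary state on ℤ^d

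We prove Theorem 1. Distances are in the sup norm, and B(x,R) is the box of radius R around x. By stationarity, trees are planted and burnt at the same rate, so ε = λs_*.

### 3.1 The upper bound and the size of s_*

Each vacant site is adjacent to at most 2d clusters. By mass transport,

$$E\big[\,|\partial\mathcal C|/|\mathcal C|\ ;\ \mathcal C\ne\emptyset\,\big]\le 2d\varepsilon .$$

By the Loomis–Whitney inequality, |∂K| ≥ |K|^{1−1/d} for every finite set K, provided |K| < L on the torus. Hence

$$\sum_{k<L}k^{1-1/d}n_k\le 2d\varepsilon, \tag{2}$$

with L = ∞ on ℤ^d. Since Σ k²n_k = ε/λ, the clusters of size at least max(s,L) have density at most ε/(λsL) ≤ ε/s. This proves the upper bound.

Suppose ε ≤ 1/4. By Markov's inequality, P(1 ≤ |𝒞| < 4s_*) ≥ 1/2. Then (2) gives 2dε ≥ ½(4ε/λ)^{-1/d}. So in all cases ε ≥ cλ^{1/(d+1)}, which is the claimed bound on s_*.

### 3.2 The lower bound

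Fix s ≤ s_*/2, and call a cluster *large* if it has at least s sites. We identify a tree with its planting. Plantings form a stationary point process in space and time, with intensity ε. The *rate* of a class of trees is its intensity. We compare rates by mass transport in space and time.

A planting y *promotes* the set Q(y) of trees that are in a large cluster just after it but were not just before. The set Q(y) has at most 2ds elements, all within distance s−1 of y. We call y a *nucleus* if it creates a large cluster and none of its neighbours was in a large cluster. Let N be the rate of nuclei.

A nucleus creates a cluster with size in [s, 2ds]. This cluster stays unchanged for an exponential time of rate at most (2d+1)·2ds. So Σ_{k=s}^{2ds} n_k ≥ cN/s, and it suffices to prove

$$N\ge c\,\varepsilon s^{-3d}. \tag{3}$$

The idea is that a large cluster either contains many nuclei or has grown slowly. In the second case it is thick, so its fire leaves an empty box, and a new nucleus appears there.

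Put ρ = 7s. Call a tree at z *deep* if the fire that burns it also burns all of B(z,ρ). Let β be the rate of deep trees.

**Step 1: β ≤ Cρ^d N.**

Consider growth without fires, started from the empty state. Let A_v(z) be the event that at time v a large cluster meets B(z,s). It depends only on the seeds in B(z,2s−1). Its probability is continuous in v and vanishes at v = 0. Since p_c < 1, it is at least 1/2 at some time v_d depending only on d.

Put J = 11^d and choose v ≤ v_d with P(A_v(z)) = 1/(2J). The sphere of radius 5s around z is covered by at most J boxes B(z_i,s) centred on the sphere. Each A_v(z_i) is independent of A_v(z). So with probability at least 1/(4J), the event A_v(z) occurs and no A_v(z_i) does. On this event, which depends only on B(z,ρ), some large cluster lies inside B(z,5s−1). Let K be the first large cluster to form inside it. Then |K| ≤ 2ds.

Now suppose that a deep tree at z burns at time t. Apply the above to the seeds after t. If no match falls on K during (t, t+v], then K also forms in the forest fire, because its boundary stays vacant until then. Since λs ≤ 1/2, the conditional probability of no such match is at least e^{−dv_d}.

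Thus, with probability at least c, there is a nucleus in B(z,ρ) that is the first planting at its site after t. Such a nucleus determines t, as the last time its site burnt. So it arises from at most (2ρ+1)^d deep trees. This proves Step 1.

**Step 2: tracing a tree back to a nucleus.**

Let A be a large constant depending on d, and put

$$T=As,\qquad k=\lceil 8ed^2sT\rceil,\qquad R=(k+1)s .$$

By (1), the trees that die in large fires have rate at least ε − λs ≥ ε/2. Let x be such a tree, and let y_0 be the planting that promotes it. If y_i is not a nucleus, it has a neighbour that was already in a large cluster. Choose one by a fixed rule, and let y_{i+1} be the planting that promoted that neighbour.

This sequence goes backwards in time and ends at a nucleus. All its trees die in the same fire as x. The site of y_i is adjacent to Q(y_{i+1}), and y_i is within distance (i+1)s of x. At least one of the following three cases holds.

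*(i) The sequence ends at some y_j with j ≤ k.* The trees x in this case have rate at most (2R+1)^d N.

*(ii) The planting y_k exists, and y_0 occurs at most T after it.* Read the sequence forwards in time. Given the past up to y_{i+1}, the planting y_i must occur at one of at most 4d²s known sites. So the expected number of such sequences starting from a given planting is at most (4d²sT)^k/k! ≤ 2^{-k}. Each sequence accounts for at most 2ds trees x. The rate of this case is at most 2ds·2^{-k}ε ≤ ε/8.

*(iii) The tree y_k exists and lives longer than T.* For a tree at z, fix a shortest lattice path from z to each site of B(z,2ρ). Call the tree *slow* if, for one of these paths, seeds fail to fall on its sites in order within time T of the planting. Each path has at most 2dρ steps. So a tree is slow with probability at most

$$(4\rho+1)^d\,2^{2d\rho}e^{-T/2}.$$

For A large this is at most (2R+1)^{-d}/8, for all s ≥ 1. Hence the trees x for which y_k is slow have rate at most ε/8.

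Suppose that y_k is not slow. A tree that joins the cluster of y_k cannot burn before y_k does. So this cluster grows along all the paths, and the fire contains B(y_k,2ρ). All the trees of this fire in B(y_k,ρ) are therefore deep. Let x spread unit mass evenly over them. Each deep tree receives mass at most ((2R+2ρ+1)/(2ρ+1))^d. So these trees x have rate at most C(R/ρ)^d β.

Adding the three cases and using Step 1 gives

$$\varepsilon/2\le \varepsilon/4+CR^dN.$$

Since R ≤ Cs³, this proves (3) and Theorem 1. ∎

## 4. The Bethe lattice

Fix T. In this section constants may depend on Δ and T, and all times are at most T.

### 4.1 Notation and two lemmas

A *branch* H is a component of 𝕋 with one site removed. That site is the *parent* of H, and its neighbour in H is the *root*. The *isolated process* on H is the forest fire on the graph H, with the same clocks.

A site is *virgin* at time t if it has received no seed by then. If the parent of H is virgin at time t, the process on H is the isolated process up to time t.

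Let h ∈ (0,1], and mark each site independently with probability 1 − e^{−h}. A set is *marked* if it contains a marked site. Put

$$f(K)=1-e^{-h|K|},\qquad g(K)=|K|e^{-h|K|},\qquad M=M_t(h)=Ef(\mathcal C_t).$$

Both f and g are subadditive over disjoint unions, and hg ≤ f.

**Lemma 5.** There is ρ = ρ(Δ,T) with the following property. Call a site *good* if it is within distance ρ of a site that is virgin at time t. Call a cluster good if at least half of its sites are good. Then E[|𝒞_t|; 𝒞_t not good] ≤ 1.

*Proof.* At most (eΔ)^n connected sets of size n contain o. The ρ-neighbourhood of a finite set S ⊂ 𝕋 has at least 2^ρ|S| sites. So the expectation is at most

$$\sum_n n(2e\Delta)^n(1-e^{-T})^{2^{\rho}n/2},$$

which is at most 1 for large ρ. ∎

Next we look at a short window (u,t], where u = t − δ ≥ 0 and δ ≤ 1/2. Write P′ and E′ for conditioning on ℋ_u. By Lemma 4, the data consisting of a site's state at time u and its clocks in the window are independent across sites under P′. Call a site

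- *closed* if it is vacant at time u and receives no seed in the window;
- *open* if it receives no match in the window, and is either occupied at time u or receives a seed in the window;
- *renewed* if it is occupied at time u and receives a seed in the window, or if it receives at least two seeds in the window.

A direct computation from Lemma 4 gives

$$P'(\text{closed})\ge e^{-T},\qquad P'(\text{open})\ge\delta/4,\qquad P'(\text{renewed})\le2\delta\,P'(\text{open}). \tag{4}$$

The *isolated run* on a branch is the isolated process during the window, started from η_u. Let H be a branch with root y. For z ∈ H, let H_z ⊂ H be the branch with root z, and let [y,z) be the path from y to z with z removed. Let D_z be the cluster of z at time t in the isolated run on H_z, except that D_z = ∅ if z burns in that run. Note that D_z depends only on the data in H_z.

**Lemma 6.** (i) Let K be the cluster of y in η_t ∩ H. Then

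$$f(K)\le\sum_{z\in H}1_{\{[y,z)\text{ renewed}\}}\big(h+f(D_z)\big),\qquad g(K)\le\sum_{z\in H}1_{\{[y,z)\text{ renewed}\}}\big(1+g(D_z)\big).$$

(ii) Let Γ be a path of open sites. Suppose that in each branch attached to Γ, the root does not burn in the isolated run. (This holds if the root is closed.) Then no site of Γ burns in the window, Γ is occupied at time t, and the attached branches follow their isolated runs.

*Proof.* A branch follows its isolated run until a fire from outside burns its root.

(i) Let S be the set of z ∈ K such that every site of the path from y to z, including z, burnt in the window. These sites are renewed. The rest of K is a disjoint union of sets K ∩ H_z, where [y,z) ⊂ S and z did not burn. Each of these sets equals D_z. Now use subadditivity.

(ii) The first fire to reach Γ would have to start in an attached branch and burn its root. Until then, that branch follows its isolated run, so this is impossible. ∎

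In Sections 4.2 and 4.3, fix δ with 2δΔe^{TΔ+1} ≤ 1/2.

### 4.2 The upper bound

**Proposition 7.** M_t(h) ≤ C√h.

Taking h = 1/s gives Theorem 2(a).

*Proof.* For t ≤ δ, the process is dominated by subcritical percolation, so M ≤ Ch. Let t > δ. For the isolated process on a branch with root r, define

$$m=E[\,f(\text{cluster of }r\text{ at time }t)\ ;\ r\text{ does not burn in }(u,t]\,].$$

We show that

$$M\le C(h+m)\qquad\text{and}\qquad m^3\le ChM. \tag{5}$$

Together these inequalities give the proposition.

*First inequality.* By Lemma 5 and mass transport within the cluster,

$$M\le h+2E[f(\mathcal C_t);\ o\text{ good}].$$

So it suffices to bound Ef(𝒞_t) for the isolated process on a branch whose root r is at distance less than ρ from o.

The cluster of o is contained in the union of the path from r to o and the clusters K of the roots y of the branches attached to that path. There are at most Δρ such branches. Apply Lemma 6(i) to each of them.

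Fix z at distance ℓ from y. Let W be the event that [r,z) is open and all its neighbours other than z are closed. By (4),

$$P'([y,z)\text{ renewed})\le(2\delta)^\ell(4/\delta)^\rho e^{T\Delta(\rho+\ell)}P'(W).$$

By Lemma 6(ii), on W ∩ {D_z ≠ ∅} the root r does not burn in the window, and its cluster contains D_z. Since W and D_z are independent under P′,

$$E[f(D_z);\ [y,z)\text{ renewed}]\le C(2\delta e^{T\Delta})^\ell m .$$

Also P([y,z) renewed) ≤ (2δ)^ℓ. There are at most Δ^ℓ choices of z, so both sums over z converge. This gives M ≤ C(h+m).

*Second inequality.* Consider the following independent events.

- The first seed at o falls in (u,t], and no match falls at o in (u,t].
- In each of three given branches at o, the isolated process has a root that does not burn in (u,t] and whose cluster is marked at time t.
- The other neighbours of o are virgin at time t.

Their intersection has probability at least cm³. On it, the three branches are isolated up to time t. So o is a *trifurcation*: it is occupied, and at least three components of 𝒞_t∖{o} are marked.

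A finite subtree with k marks has at most (k−2)_+ trifurcations. By mass transport, the probability that o is a trifurcation is at most the probability that o is marked and 𝒞_t contains another mark. This is at most hM. ∎

### 4.3 Burning forces a heavy tail

**Proposition 8.** For every interval I ⊂ [0,T] and every h ∈ [λ²,1],

$$b(I)\le Ch^{-1/2}\int_IM_t(h)\,dt+C\sqrt h .$$

*Proof.* Let A be the event that 𝒞_t is marked. Let Φ be the expected number of vacant sites that are pivotal for A. Compensating the jumps due to seeds and matches gives, in integrated form,

$$\frac{dM}{dt}=\Phi-\lambda E[\,|\mathcal C_t|f(\mathcal C_t)\,].$$

We also have E|𝒞_t| = E[|𝒞_t|f(𝒞_t)] + Eg(𝒞_t), and Eg(𝒞_t) ≤ M/h. By Proposition 7,

$$b(I)\le\int_I(\Phi+\lambda M/h)\,dt+C\sqrt h .$$

Since λ ≤ √h, it remains to prove

$$\Phi\le C(M+h)/\sqrt h. \tag{6}$$

Let Φ° count only the vacant pivotal sites of age at least δ. We first bound Φ°, and then compare Φ with it.

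*Old sites.* Condition on the ages at time t. Explore 𝒞_t one site at a time, and stop at the first occupied marked site. Let S be the set of examined sites, and put

$$X=\sum_{x\in S,\ a_t(x)\ge\delta}\frac{1_{\{x\in\eta_t\}}-p_x}{p_x}.$$

A pivotal site is always examined, and the event {x ∈ S} is independent of the state of x. Hence Φ° = E[X; A].

The summands of X are martingale increments, with variances (1−p_x)/p_x ≤ 1/δ. The expected number of occupied sites examined is M/(1−e^{−h}) ≤ 2M/h. So E|S| ≤ 1 + 2ΔM/h. By Cauchy–Schwarz,

$$\Phi^\circ\le\sqrt{M(1+2\Delta M/h)/\delta}\ \le\ C(M+h)/\sqrt h .$$

*All sites.* Let y_1,…,y_Δ be the neighbours of o, and let K_i be the cluster of y_i in its branch. Put

$$\Psi=E[g(K_1)f(K_2);\ o\text{ vacant}].$$

Define Ψ° in the same way, with the extra condition a_t(o) ≥ δ. Mass transport to the pivotal site gives

$$\Phi\le h+2\Delta M+\Delta^2\Psi,\qquad \Psi^\circ\le\Phi^\circ .$$

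Here h + 2ΔM bounds the cases in which the pivotal site is itself the starting site or is itself marked. So (6) follows once we show that Ψ ≤ C(h + M + Ψ°).

By Lemma 6(i),

$$g(K_1)f(K_2)\le\sum_{z_1,z_2}1_{\{[y_1,z_1)\text{ and }[y_2,z_2)\text{ renewed}\}}\big(1+g(D_{z_1})\big)\big(h+f(D_{z_2})\big).$$

Let ℓ be the total number of sites in the two paths. There are at most (ℓ+1)Δ^ℓ pairs with a given ℓ.

Closing the parent of H_z shows that Ef(D_z) ≤ e^T M. So the terms h, hg(D_{z_1}) and f(D_{z_2}) contribute at most C(h+M).

For the remaining term, let W be the following event: o is closed, both paths are open, and every other neighbour of o or of the paths is closed, apart from z_1 and z_2. By (4),

$$P'(\text{both paths renewed})\le(2\delta)^\ell e^{T\Delta(\ell+1)}P'(W).$$

Suppose that W holds and both D_{z_i} are nonempty. By Lemma 6(ii), o is vacant with age at least δ, and K_i = [y_i,z_i) ∪ D_{z_i}. Hence

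$$g(D_{z_1})f(D_{z_2})\le e^{\ell}g(K_1)f(K_2).$$

The remaining term therefore contributes at most

$$C\sum_\ell(\ell+1)(2\delta\Delta e^{T\Delta+1})^\ell\,\Psi^\circ\le C\Psi^\circ .\qquad∎$$

Taking h = λ² and using Proposition 7, we get

$$b(I)\le C(|I|+\lambda). \tag{7}$$

### 4.4 The fires never pause

We must still exclude that the fires overshoot and leave the system subcritical for a while. The key point is that, outside an exponentially unlikely event, few of the branches along a long path are likely to catch fire soon.

For a branch H, let Q_t^H(R) be the probability that the cluster of the root within H has at least R sites, under the product measure given by the ages at time t. It is an increasing function of finitely many ages.

**Lemma 9.** For the isolated process on a branch, and for every θ > 0,

$$\lim_{R\to\infty}\ \sup_\lambda\ P\Big(\sup_{t\le T}Q^H_t(R)>\theta\Big)=0 .$$

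*Proof.* Call an occupied site an *s-fork* if removing it from its cluster leaves at least three components of size at least s. A finite subtree F has at most |F|/s such sites. A tree that is an s-fork remains one until it burns. Apply mass transport within each fire, and within each cluster present at time T. This shows that a given site of 𝕋 is an s-fork at some time t ≤ T with probability at most T/s. For the isolated process, the bound is Te^T/s.

Choose n with (1−e^{−T})^n ≤ θ/4, and let R ≥ Δ^n(s+1). Consider a product measure on H with all p_x ≤ 1−e^{−T}, under which the root cluster has at least R sites with probability greater than θ.

For z at depth n, let E_z be the event that the root cluster has at least s sites in H_z. The probabilities of these events sum to more than θ, and each is at most θ/4. So three of them have probability at least θ/(2Δ^n). By Harris' inequality, all three occur with probability at least c = (θ/(2Δ^n))³. In that case there is an s-fork at depth less than n.

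Apply this at the first time in a finite grid at which Q_t^H(R) > θ, using Lemma 4, and then refine the grid. The probability in the lemma is at most Δ^n Te^T/(cs). ∎

**Lemma 10.** For all α, θ_0 > 0 there is R such that the following holds for all λ, u ≤ T and n, in all sufficiently large finite volumes. Let Γ be a path of n sites. With probability at least 1 − 2(2Δ)^{-n}, at most αn sites of Γ have an attached branch H with Q_u^H(R) > θ_0.

*Proof.* Let H be attached to Γ. An *input* to H is a fire that starts outside H and burns the parent of H. Let K_1, K_2, … be the sets of trees in H burnt by the successive inputs. They may be empty.

*Erasing inputs.* For each tree in K_1,…,K_j, delete all the seeds that fall on its site during its life, including the one that planted it. Run the isolated process on H with the remaining clocks. Until input j+1, it equals the true process with those trees removed.

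This follows by induction over the clock rings. Trees in the same cluster die together, so each cluster within H consists either entirely of erased trees or contains none. Moreover no match falls on an erased tree.

The erased process has fewer fires than the true one. So its ages, and its values of Q^H, are at least the true ones. If K_1,…,K_j all have size at most R′, then the deleted seeds lie within distance R′ of the root.

*Parameters.* Put a = (2/α)(1 + log 2Δ). Choose θ ≤ θ_0 with 2θe^a ≤ 1. Choose k ≥ 1 such that a site receives more than k seeds by time T with probability at most θ. Put θ′ = θ/(kΔ).

Let ℰ(R′,R″) be the event that, after deleting some set of seeds within distance R′ of the root, the isolated process satisfies sup_{t≤T} Q_t^H(R″) > θ′. This event depends only on the clocks in H. Summing over the deleted set with the Mecke formula gives

$$P(\mathcal E(R',R''))\le \exp(T\Delta^{R'+1})\ P\Big(\sup_{t\le T}Q_t^H(R'')>\theta'\Big),$$

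where the last probability refers to the isolated process. By Lemma 9 we can choose 0 = R_0 ≤ R_1 ≤ … ≤ R_{k+1} = R such that each ℰ(R_j,R_{j+1}) has probability less than θ/((k+1)Δ).

*Exceptional sites.* Call x ∈ Γ *faulty* if it receives more than k seeds, or if some ℰ(R_j,R_{j+1}) occurs in a branch attached to x. Different sites are faulty independently, each with probability at most 2θ.

For j ≤ k, call input j to H *unlucky* if Q^H(R_j) ≤ θ′ just before it and yet |K_j| ≥ R_j. There are at most kΔn inputs to consider.

At a fire, condition on the earlier history, on the ignition time and site, and on the part of the fire in Γ and in the ignited branch. By Lemma 4, the root clusters of the other branches are independent samples from their product measures. So each input is unlucky with conditional probability at most θ′, given the previous ones.

Let X be either the number of faulty sites or the number of unlucky inputs. In both cases Ee^{aX} ≤ exp(2θe^a n) ≤ e^n. Hence P(X ≥ αn/2) ≤ (2Δ)^{-n}.

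Finally, suppose that x is not faulty and that a branch H attached to x has no unlucky input. Then H has at most k inputs. We argue by induction on j. If |K_i| < R_i for all i ≤ j, erasing these inputs shows that Q^H(R_{j+1}) ≤ θ′ until input j+1. That input is not unlucky, so |K_{j+1}| < R_{j+1}. It follows that Q_u^H(R) ≤ θ′ ≤ θ_0. ∎

**Proposition 11.** For every bounded interval I ⊂ [t_c,∞) of positive length, liminf_{λ→0} b(I) > 0.

*Proof.* Take T = sup I, and suppose that b(I) → 0 along a sequence λ → 0. Pass to a subsequence along which the measures b converge on [0,T] to a measure b_∞. By (7), b_∞ has no atoms. All limits below are along this subsequence.

Let ξ[t,t′] be η_t together with all the sites that receive a seed in (t,t′]. If no site within distance s of o burns during that interval, then ξ[t,t′] and η_{t′} agree within that distance. Theorem 2(a) therefore gives

$$b_\infty([t,t'])=0\quad\Longrightarrow\quad P(o\text{ is in an infinite cluster of }\xi[t,t'])\to0 . \tag{8}$$

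The set ξ[0,T] is supercritical Bernoulli percolation, so b_∞([0,T]) > 0. Hence there are t, γ > 0 with t + 2γ ≤ T such that

$$b_\infty([t,t+2\gamma])=0,\qquad b_\infty([t-\delta,t])>0\ \text{ for all }\delta\in(0,t).$$

**Step 1: the mean cluster size at time t+γ diverges.**

Put κ = e^{−T}(1−e^{−γ}). Choose α, θ_0 > 0 so small that

$$\Lambda:=(1+\kappa)(1-2\theta_0)^\Delta e^{-T\Delta\alpha}>1 .$$

Take R from Lemma 10. Choose δ < min(t,1/2) with (Δ+1)Rδ ≤ θ_0, and use the window (u,t] with u = t−δ. Let N_n = Δ(Δ−1)^{n−2} be the number of paths of n sites starting at o, and let Γ be one of them.

The site o burns in the window with probability at least b([u,t])/2, because each further burning needs a new seed. A fire that contains o and has more than Δ^n sites contains one of the N_n paths. Each site of that path was occupied at time u or received a seed in the window. Hence

$$\liminf N_nP(\Gamma\text{ open})\ge b_\infty([u,t])/2 .$$

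Suppose that Q_u^H(R) ≤ θ_0. A root cluster with fewer than R sites changes at rate at most (Δ+1)R. So the root of H burns in the isolated run with P′-probability at most 2θ_0. In any other branch, the root is closed with P′-probability at least e^{−T}. Lemmas 6(ii) and 10 give

$$P(\Gamma\subset\eta_t)\ge(1-2\theta_0)^{\Delta n}e^{-T\Delta\alpha n}\big(P(\Gamma\text{ open})-2(2\Delta)^{-n}\big).$$

By Lemma 4, the seeds in (t,t+γ] multiply each conditional occupation probability by at least 1+κ. Thus

$$P(\Gamma\subset\eta_{t+\gamma})\ge(1+\kappa)^nP(\Gamma\subset\eta_t)-n\,b([t,t+\gamma]).$$

Combining the three inequalities,

$$\liminf E\big[\min(|\mathcal C_{t+\gamma}|,N_n)\big]\ge\Lambda^n\big(b_\infty([u,t])/2-2^{1-n}\big).$$

The right side tends to infinity with n. By Theorem 2(a), the cluster sizes are tight. Therefore

$$\lim_{n\to\infty}\ \liminf_{\lambda\to0}\ E\big[\,|\mathcal C_{t+\gamma}|\ ;\ |\mathcal C_{t+\gamma}|\le n\,\big]=\infty . \tag{9}$$

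**Step 2: further growth creates an infinite cluster.**

Write ξ = ξ[t+γ,t+2γ]. The words "virgin", "good" and "cluster" now refer to time t+γ. Fix n.

Let H be a branch with a virgin parent w. Call a virgin site w′ ∈ H a *child* of w if it is within distance n+2ρ of w, and the path from w to w′, with w removed, lies in ξ and contains no other virgin site. Assign to each child one branch pointing away from w.

These branches are disjoint. Their clocks have no influence on which sites are children, because fires have not crossed virgin sites. Iterating the construction therefore gives a Galton–Watson process. Its number of offspring is bounded independently of λ.

To bound the mean, take good sites x and y at distance more than 2ρ, in the same cluster of size at most n. Choose nearest virgin sites w and w′ to x and y, breaking ties at random. Then w ≠ w′, and no virgin site lies strictly between them. The path between them lies in ξ with conditional probability at least (1−e^{−γ})^{2ρ}. Each pair (w,w′) arises from a bounded number of pairs (x,y). By mass transport and Lemma 5, the mean number of children is at least

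$$c\,E\big[\,|\mathcal C_{t+\gamma}|\ ;\ |\mathcal C_{t+\gamma}|\le n\,\big]-C,$$

with c and C independent of n and λ.

By (9), we can fix n so that this mean is at least 2 for all small λ in the subsequence. The survival probability is then bounded away from 0. So is the probability that o lies in an infinite cluster of ξ. This contradicts (8). ∎

### 4.5 Proof of Theorem 2(b)

By Propositions 8 and 11, there are c_1, h_0 > 0 such that

$$\int_IM_t(h)\,dt\ge c_1\sqrt h\qquad\text{whenever }\lambda^2\le h\le h_0 .$$

By Theorem 2(a),

$$M_t(h)\le hE[\min(|\mathcal C_t|,s)]+P(|\mathcal C_t|\ge s)\le Ch\sqrt s+P(|\mathcal C_t|\ge s).$$

Take h = a/s, where a ≤ h_0 is a small constant and s ≤ aλ^{-2}. Then

$$\int_IP(|\mathcal C_t|\ge s)\,dt\ge(c_1\sqrt a-CTa)\,s^{-1/2},$$

and the constant is positive for small a.

The order of the mean follows from (1), (7) and Proposition 11. Finally, Markov's inequality bounds the integral by C/(λs). So the lower bound cannot extend beyond s of order λ^{-2}. ∎

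## 5. The parameter-free process

Let G be as in Theorem 3, with degree Δ. Let Π be the transition operator of simple random walk on G. Nonamenability means that ‖Π‖ < 1 on ℓ²(G).

### 5.1 Proof of Theorem 3(a)

Observe the process at an independent uniform time in [0,T]. Call a cluster large if it has at least s sites. Let L be the union of the large clusters, and let q = P(o ∈ L).

Call a vacant site a *junction* if it is adjacent to two distinct large clusters. Consider the trees of one fire, or of one cluster present at time T, and suppose there are k of them. At most k/s of them are nuclei, in the sense of Section 3.2. Each planting at a junction reduces the number of large clusters, and only nuclei increase it. So at most k/s of these trees were planted at junctions. On average at most T trees are planted at each site. Mass transport gives

$$P(o\text{ is a junction})\le1/s. \tag{10}$$

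The age of o is reset at time 0, and on average at most (Δ+1)T times afterwards. Hence

$$P(\text{the age of }o\text{ is less than }a)\le(\Delta+2)a. \tag{11}$$

Let (X_i) be an independent random walk started at o. By mass transport and Cauchy–Schwarz,

$$P(X_0,X_{2n}\in L)=E\big[(\Pi^n1_L(o))^2\big]\ge q^2 .$$

Since clusters are finite, mass transport also gives

$$P(X_{2n}\in\mathcal C)=E\big[\langle1_{\mathcal C},\Pi^{2n}1_{\mathcal C}\rangle/|\mathcal C|\ ;\ \mathcal C\ne\emptyset\big]\le\|\Pi\|^{2n}.$$

Choose the least n with ‖Π‖^{2n} ≤ q²/4, and put a = q²/(4(2n+1)(Δ+2)). By (11), there is a deterministic walk of length 2n with the following property. With probability at least q²/2, its endpoints lie in distinct large clusters and all its sites have age at least a.

On this event, occupy the vacant sites of the walk one at a time, and stop just before the endpoints become connected. The resulting configuration has a junction on the walk. Given the ages, each change multiplies the probability by at least a, by Lemma 4. There are at most 2^{2n+1} possible sets of changed sites. So (10) gives

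$$q^2/2\le(2/a)^{2n+1}(2n+1)/s .$$

Since n ≤ C log(2/q), it follows that log s ≤ C log²(2/q). This is (a). ∎

### 5.2 Proof of Theorem 3(b) and (c)

Let λ_m → 0. For (b), let η^m be the process with match rate λ_m. For (c), shift this process by an independent uniform time in [0,m]. In that case, regard each tree present at the new time 0 as planted by a seed at time −1.

**Construction.** For each site, record its initial state, its seed times, its burning times, and the sizes of the corresponding fires. For each burning and each site y, record also the *gap* from that burning to the next seed at y. These data lie in a countable product of compact spaces. Convergence in Theorem 3 means convergence in law of these data. By passing to a subsequence and using Skorokhod's representation, we may assume that they converge almost surely.

The limit has the following properties.

- The seeds are Poisson, and each site burns finitely often in bounded time.
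- Every burning at a finite time has infinite fire size, by the remark after (1).
- The gaps are positive, because they are exponentially distributed for every m. So if a burning and a seed have the same limiting time, then the seed comes first for all large m.

Declare that x ∈ η_t if x has a seed at some time σ ≤ t and no burning in [σ,t]. Then x ∈ η*_t exactly when x has a seed at some time σ ≤ t and no burning in [σ,t).

Outside the countable set of limiting seed and burning times, η^m_t converges to η_t site by site. Invariance under automorphisms passes to the limit, and so does the independence of future seeds from the past. By (a) and Fubini's theorem, almost surely η_t has no infinite cluster for almost every t.

**Only infinite clusters burn.** Let x ∈ η*_t∖η_t. Then x burns in η^m at times t_m → t, in fires whose sizes tend to infinity. For each s, some connected set K ∋ x of size s lies in infinitely many of these fires.

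Each y ∈ K has a seed before t_m, with no burning between that seed and t_m. Pass to the limit, using the rule above for ties. This gives y ∈ η*_t. Since s is arbitrary, the cluster of x in η*_t is infinite.

**Infinite clusters burn at once.** Let x ∈ η_t, and choose γ > 0 such that x does not burn in [t,t+γ]. Let K be a finite connected subset of η*_t containing x. For each y ∈ K, choose a seed σ_y ≤ t with no burning of y in [σ_y,t). Let σ_y^m be the corresponding seed times for η^m, and let σ^m be their maximum.

For large m, no y ∈ K burns during [σ_y^m,σ^m]. Otherwise such a burning and the seed at time σ^m would both converge to t, with the burning coming first. So K is fully occupied at time σ^m, and it stays occupied until x burns.

It follows that the cluster of x in η*_t is contained in η_{t′} for almost every t′ ∈ (t,t+γ). This cluster is therefore finite.

Thus η is a parameter-free forest fire.

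**End of (b).** Let t > t_c. Suppose that, in some subsequential limit, o almost surely does not burn before t. Then no site does, and η_{t′} is supercritical Bernoulli percolation for t_c < t′ < t. This is impossible, because all clusters are finite. So o burns before t with positive probability in every subsequential limit. This proves (b).

**End of (c).** A further time shift by t changes the law of η^m by O(t/m) in total variation. So the limit is stationary. Its density ε of vacant sites is positive, since its clusters are finite. Trees are planted, and hence burnt, at rate ε.

Fix s. Every tree that burns has its cluster pass from size less than s to size at least s at some planting. Let Y be 1 plus the sum of the cluster sizes of the neighbours of o. A planting at o causes this passage for at most Y·1{Y ≥ s} trees. By mass transport,

$$\varepsilon\le E[Y;\ Y\ge s]\qquad\text{for every }s.$$

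Hence EY = ∞. Since EY = 1 + ΔE|𝒞|, we conclude that E|𝒞| = ∞. ∎
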